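\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Smooth functions on domains]{Spaces of smooth functions on domains
and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le p<\infty$, $p\ne2$. We show that the Sobolev space
$W^{k,p}(\Omega)$ of a bounded domain $\Omega\subset\R^n$ may fail the
approximation property, and so may have no Schauder basis. This happens for
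all $k\ge1$ and $n\ge2$, with exactly one exception: the first order spaces
have the bounded approximation property for every open set on the plane. For
$n\ge3$, the examples extend to spaces generated by differential expressions
with mixed homogeneity.

The examples come from a realization theorem: every closed subspace of
$\ell^p$ (weak$^*$ closed if $p=1$) is complemented in some Sobolev space.
\end{abstract}
\maketitle

\section{Introduction}

A function on an interval is recovered from its $k$th derivative and $k$
constants, so the Sobolev space $W^{k,p}$ of an interval is merely another copy
of $L^p$. How much of this survives in several variables is an old question of
Banach space theory. For the uniform norm, negative answers go back to
Grothendieck, Henkin \cite{H}, and Kislyakov \cite{K}. Kislyakov, Maksimov, and
Stolyarov \cite{KMS} treated the space generated on the torus by an arbitrary
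finite collection of differential operators with constant coefficients. They
proved that it is not isomorphic to a complemented subspace of $C(K)$ as soon
as the senior parts of the operators, relative to some pattern of mixed
homogeneity, span a space of dimension at least two. Tselishchev \cite{Ts}
showed that it then has no local unconditional structure. The survey \cite{PW}
describes parallel results for the $L^1$-norm.

All these spaces keep one basic feature of $L^p$ and $C(K)$. Recall that a
Banach space has the \emph{approximation property} if its identity operator can
be approximated by finite rank operators uniformly on each compact set. It has
the \emph{bounded} approximation property if the norms of these operators can be
kept below a fixed constant. Both properties follow from the existence of a
Schauder basis, and both pass to complemented subspaces. On the torus they are
provided by the Fej\'er means. Here we ask whether they persist when the torus
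is replaced by a domain.

The known answers are positive. Sobolev spaces on smooth compact manifolds have
bases \cite{CF}. If $\Omega$ admits a bounded linear extension operator, then
$W^{k,p}(\Omega)$ is complemented in $W^{k,p}(\R^n)$ and has the bounded
approximation property; for $1<p<\infty$ it is isomorphic to $L^p$, see
\cite{PW}. Even the nonseparable space $BV(\R^n)$ has the bounded approximation
property \cite{ACPP}. The closest result without any regularity of the boundary
is due to Roginskaya and Wojciechowski \cite{RW}, who established this property
for $W^{1,1}(\Omega)$ when $\Omega$ is a simply connected planar domain. We know
of no earlier example of a space $W^{k,p}(\Omega)$, $p<\infty$, without it.

The next two theorems settle the question for all values of the parameters (the
cases $p=2$ and $n=1$ are trivial). Throughout, the scalars are real, and a
domain is a connected open set.

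\begin{theorem}\label{main1}
Let $1\le p<\infty$, $p\ne2$, $k\ge1$, $n\ge2$, and $(n,k)\ne(2,1)$. There is a
bounded domain $\Omega\subset\R^n$ such that $W^{k,p}(\Omega)$ fails the
approximation property. In particular, this space has no Schauder basis and is
not isomorphic to a complemented subspace of an $L^p$-space.
\end{theorem}

\begin{theorem}\label{main2}
Let $1\le p<\infty$. For every open set $\Omega\subset\R^2$, the space
$W^{1,p}(\Omega)$ has the bounded approximation property, with a constant
depending only on $p$.
\end{theorem}

Theorem \ref{main1} is a consequence of a much stronger fact, which we state in
the framework of \cite{KMS}. Let $T=\{T_1,\dots,T_l\}$ be a collection of
differential operators with constant coefficients that contains $\id$. We denote
by $W^T_p(\Omega)$ the space of all $u$ with
$\|u\|_T=\sum_j\|T_ju\|_{L^p(\Omega)}<\infty$.

\begin{definition}
Let $n\ge3$, and let $\partial_i^{k_i}$ be the highest pure power of
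$\partial_i$ that occurs in some operator of $T$. The collection $T$ is
\emph{full} if it contains $\id$ and the operators $\partial_i$ and
$\partial_i^{k_i}$ for $i=1,2,3$.
\end{definition}

For example, if $a_1,\dots,a_n\ge1$, then the monomials $\partial^\alpha$ with
$\sum\alpha_i/a_i\le1$ form a full collection. This covers the usual Sobolev
spaces and the anisotropic spaces of every pattern of mixed homogeneity.

\begin{theorem}\label{main3}
Let $1\le p<\infty$, and let $X$ be a closed subspace of $\ell^p$, weak$^*$
closed if $p=1$.

\textup{(a)} If $n\ge3$ and $T$ is full, then $X$ is isomorphic to a
complemented subspace of $W^T_p(\Omega)$ for some bounded domain
$\Omega\subset\R^n$.

\textup{(b)} If $k\ge2$, then $X$ is isomorphic to a complemented subspace of
$W^{k,p}(\Omega)$ for some bounded domain $\Omega\subset\R^2$.
\end{theorem}

Thus, whatever pathology passes from a complemented subspace to the whole space
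and occurs in such an $X$ also occurs in a Sobolev space. The proof also gives a
bounded domain in $\R^3$ for which $BV(\Omega)$ fails the approximation property
(Remark \ref{bv}).

For (a), we first encode $X$ in a weighted graph. The projection averages the
slopes of a function over an infinite product of intervals. This device is
borrowed from Godefroy and Kalton \cite{GK}; a related argument gave a compact
metric space whose Lipschitz-free space fails the approximation property
\cite{GO}. Then we build a domain that imitates the graph. That
three-dimensional microstructures can imitate networks is familiar in
homogenization, see \cite{CS}. Here infinitely many scales must coexist in one
domain. On the plane an arbitrary graph cannot be drawn, and this is the reason
for Theorem \ref{main2}. For $k\ge2$, however, two creases of a piecewise
polynomial function can cross without interacting, which leads to (b).

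Some questions remain. We do not know whether $W^{1,p}(\Omega)$ has a basis for
every planar domain, or whether it is isomorphic to $L^p$ for all such domains
when $1<p<\infty$. The uniform norm is not treated here.

In \S\ref{S1} we prove Theorem \ref{main2}. In \S\ref{S2} we reduce Theorems
\ref{main1} and \ref{main3} to a realization theorem, whose proof occupies
\S\ref{S3}. For the Banach space background we refer to \cite{LT}.

\section{Where Theorem \ref{main1} stops}\label{S1}

\subsection{Linear extension on graphs}
A \emph{network} is a countable graph with a number $c_e\ge0$ attached to each
edge $e$. The \emph{energy} of a function $a$ on its vertices is
\[
\E(a)=\sum_{e=vv'}c_e|a(v)-a(v')|^p .
\]
We use the decomposition theorem of Klein, Plotkin, and Rao \cite{KPR} in the
following form (see \cite{FT}). \emph{Let $d$ be the path metric of a finite
connected graph with positive edge lengths and with no $K_6$ minor. For every
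$\Delta>0$ there is a random partition of the vertices into clusters of diameter
at most $\Delta$ that separates any two vertices $v,v'$ with probability at most
$Cd(v,v')/\Delta$, where $C$ is an absolute constant.}

\begin{lemma}\label{ext}
Suppose that a network has a vertex $o$ adjacent to all others, and becomes
planar when $o$ is deleted. Let $A$ be a finite set of vertices containing $o$.
Then there are probability measures $\rho_v$ on $A$, with $\rho_v=\delta_v$ for
$v\in A$, such that the operator $U_\rho a(v)=\int a\,d\rho_v$ satisfies
$\E(U_\rho a)\le C^p\E(a)$ for all $a$. The constant $C$ is absolute.
\end{lemma}

The random retraction in the proof is that of \cite{CKR} and \cite{LN}. Its
combination with the minimax theorem was used in \cite{EGK} in a setting that
corresponds to $p=1$.

\begin{proof}
The admissible families $\rho$ form a compact convex set in the topology of
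pointwise convergence. By exhaustion, we may therefore assume that the graph is
finite. It has no $K_6$ minor. The functions
\[
\rho\mapsto\sum_{i=1}^m\bigl(\E(U_\rho a_i)-C^p\E(a_i)\bigr),
\]
indexed by finite families $(a_i)$, are continuous and convex, and they form a
convex cone. By Ky Fan's minimax lemma, it suffices to show that each of them is
nonpositive somewhere.

Regard $(a_i)$ as a map $\mathbf a$ with values in $\ell^p_m$. Give the edge
$vv'$ the length $\|\mathbf a(v)-\mathbf a(v')\|+\varepsilon$, and let $d$ be
the path metric. Then $\mathbf a$ is $1$-Lipschitz. Put $r(v)=d(v,A)$. For every
integer $j$ take a random partition as above with $\Delta=2^j$, and let $\theta$
be uniform on $[0,1)$ and independent of the partitions. For $v\notin A$, put
$j(v)=\lfloor\log_2r(v)+\theta\rfloor$. Let $\pi(v)$ be a point of $A$ nearest
to the cluster of $v$ in the $j(v)$th partition, ties being broken by a fixed
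rule. On $A$, put $\pi(v)=v$. Then $d(v,\pi(v))\le3r(v)$.

If $d(v,v')\ge r(v)/2$, it follows that $d(\pi(v),\pi(v'))\le16d(v,v')$.
Otherwise, $d(\pi(v),\pi(v'))\le8r(v)$. In this case $\pi(v)=\pi(v')$ unless
$j(v)\ne j(v')$ or the $j(v)$th partition separates $v$ from $v'$, and these
events have probability at most $Cd(v,v')/r(v)$. So, in both cases,
$\mathbb E\,d(\pi(v),\pi(v'))\le Cd(v,v')$.

Let $\rho_v$ be the law of $\pi(v)$. For every edge $vv'$ we obtain
\[
\|U_\rho\mathbf a(v)-U_\rho\mathbf a(v')\|
\le C\bigl(\|\mathbf a(v)-\mathbf a(v')\|+\varepsilon\bigr).
\]
It remains to sum the $p$th powers with the weights $c_e$ and to let
$\varepsilon\to0$, using compactness once more.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Fix $\delta>0$. Consider the maximal dyadic squares $Q$ of side $\ell(Q)\le\delta$
such that the closed concentric square $9Q$ lies in $\Omega$. They tile
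$\Omega$, and the sides of touching squares differ by a factor of at most $2$.
Join two squares by an edge with $c_e=\min(\ell(Q),\ell(Q'))^{2-p}$ if they
share a segment. This graph is planar. Add a vertex $o$ and join it to every $Q$
with $c_e=|Q|$. Let $D$ be the space of functions of finite energy that vanish
at $o$, with the norm $\E^{1/p}$.

Let $A\ni o$ be finite. Apply Lemma \ref{ext} after replacing $c_e$ by zero on
the edges with both ends in $A$, and denote the resulting energy by $\E_A$. We
get a finite rank operator $U_A$ on $D$. Since $U_Aa-a$ vanishes on $A$, we have
\[
\E(U_Aa-a)=\E_A(U_Aa-a)\le(C+1)^p\E_A(a).
\]
So, the $U_A$ are uniformly bounded and tend to the identity strongly as $A$
exhausts the graph.

Take a standard partition of unity with $\varphi_Q$ supported in $\frac54Q$ and
$|\nabla\varphi_Q|\le C/\ell(Q)$. Let $\Phi_\delta u\in D$ be the family of the
averages of $u$ over the squares, and let $\Theta_\delta a=\sum_Qa(Q)\varphi_Q$.
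The operator $\Phi_\delta\colon W^{1,p}(\Omega)\to D$ is bounded by the
Poincar\'e inequality. To bound $\Theta_\delta\colon D\to W^{1,p}(\Omega)$, we
write $\nabla\Theta_\delta a=\sum_{Q'}(a(Q')-a(Q))\nabla\varphi_{Q'}$ on $Q$.
Only squares touching $Q$ contribute, and each is joined to $Q$ by at most two
edges between such squares. The bounds depend only on $p$. Moreover, the Sobolev
norm of $\Theta_\delta\Phi_\delta u$ on $Q$ is controlled by that of $u$ on the
union of the squares touching $Q$.

Let $u\in W^{1,p}(\Omega)\cap C^\infty(\Omega)$ and $\delta\to0$. On each compact
set, $\Theta_\delta\Phi_\delta u\to u$ uniformly and the gradients stay bounded.
Outside a large compact set, the Sobolev norms of these functions are uniformly
small. Hence $\Theta_\delta\Phi_\delta u\to u$ weakly in $W^{1,p}(\Omega)$, also
for $p=1$. Such $u$ are dense by the Meyers--Serrin theorem. Thus, the identity
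lies in the weak operator closure of the bounded family of finite rank operators
$\Theta_\delta U_A\Phi_\delta$. Therefore it lies in the strong closure of the
convex hull of this family. \qed

\section{Failure of approximation}\label{S2}

\subsection{A reduction}
A \emph{list} is a sequence $\Psi=(\psi_t)_{t\ge1}$ of finitely supported
sequences of rational numbers that includes all unit vectors. We view $\psi_t$
both as a vector and as a linear form on $\R^{\mathbb N}$. Let $Y_\Psi$ be the
space of all sequences $y$ with
\[
\|y\|_\Psi=\Bigl(\sum_t|\psi_t(y)|^p\Bigr)^{1/p}<\infty .
\]
Clearly, $\|y\|_\infty\le\|y\|_p\le\|y\|_\Psi$.

\begin{theorem}\label{real}
Let $\Psi$ be a list. In each of the cases \textup{(a)} and \textup{(b)} of
Theorem \textup{\ref{main3}}, there is a bounded domain such that the
corresponding space $W$ admits bounded operators $J\colon Y_\Psi\to W$ and
$R\colon W\to Y_\Psi$ with $RJ=\id$.
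\end{theorem}

This will be proved in \S\ref{S3}. Together with the next lemma, it yields
Theorem \ref{main3}.

\begin{lemma}
Every space $X$ as in Theorem \textup{\ref{main3}} is isomorphic to a
complemented subspace of some $Y_\Psi$.
\end{lemma}

\begin{proof}
The space $X$ is the common kernel of a finite or infinite sequence of linearly
independent functionals $\phi_t$ that belong to $\ell^{p'}$ if $p>1$, and to
$c_0$ if $p=1$. Orthonormalize them with respect to the scalar product
$\sum_s2^{-s}\phi_s\phi'_s$, and put $v_t=(2^{-s}\phi_{t,s})_s\in\ell^p$. Then
$\phi_{t'}(v_t)=\delta_{tt'}$. Choose rational numbers $\varepsilon_t>0$ with
$\sum\varepsilon_t\|v_t\|_p\le1$, and finitely supported rational vectors
$\phi_t'$ with $\|\phi_t-\phi_t'\|_{p'}\le2^{-t}\varepsilon_t$. Let $\Psi$
consist of the unit vectors and the vectors $\phi_t'/\varepsilon_t$.

For $x\in X$ we have $|\phi_t'(x)|/\varepsilon_t\le2^{-t}\|x\|_p$, whence
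$\|x\|_p\le\|x\|_\Psi\le2\|x\|_p$. For $y\in Y_\Psi$ we have
$|\phi_t(y)|\le2\varepsilon_t\|y\|_\Psi$. So, $y\mapsto y-\sum_t\phi_t(y)v_t$ is
a bounded projection of $Y_\Psi$ onto $X$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Following Enflo's work \cite{En}, subspaces of $\ell^p$ without the
approximation property were found by Davie and Figiel for $p>2$, and by
Szankowski \cite{Sz} for $1\le p<2$; see \cite[Theorems 2.d.6 and 1.g.4]{LT}.
Thus, for $p>1$, Theorem \ref{main1} follows from Theorem \ref{main3}. For $p=1$
we need a weak$^*$ closed example. Szankowski's construction provides one; to
make this visible, we reproduce his argument with a simple choice of blocks.

\begin{lemma}
Some weak$^*$ closed subspace of $\ell^1$ fails the approximation property.
\end{lemma}

\begin{proof}
The coordinates will be indexed by binary words. To a word of length at least
$2$ we assign a \emph{class} $c\in\mathbb Z/12\mathbb Z$ that encodes
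bijectively its length modulo $3$ and its last two letters. Two words of class
$c$ are put in one \emph{block} if they have the same length and the same
letters in all positions congruent to $c$ modulo $12$. Shorter words form blocks
of one element. Let $Z$ be the $\ell^1$-sum of the spaces $\ell^2(B)$ over all
blocks $B$, and let
\[
X=\{x\in Z\colon 2(x_{w0}-x_{w1})=x_{w00}+x_{w01}+x_{w10}+x_{w11}
\text{ for all }w\}.
\]
By the Khinchin inequality, $Z$ embeds in $\ell^1$ block by block. The image of
$X$ is defined by finitely supported equations, so it is weak$^*$ closed.

The vectors $z_w=e_{w0}-e_{w1}+\sum_{a,b}e_{wab}$ belong to $X$. On $X$, put
$z_w^*(x)=\frac12(x_{w0}-x_{w1})=\frac14\sum_{a,b}x_{wab}$. For an operator $U$
on $X$, let
\[
\tau_n(U)=2^{-n}\sum_{|w|=n}z_w^*(Uz_w).
\]
Then $\tau_n(\id)=1$. If $U$ has finite rank, then $\tau_n(U)\to0$, because
$\|z_w\|\le6$ and the coordinates of every $x\in X$ tend to zero. Using the
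first formula for $z^*$ in $\tau_{n+1}$ and the second in $\tau_n$, we get
\[
\tau_{n+1}(U)-\tau_n(U)=2^{-n-2}\sum_{|w|=n}\sum_{a,b}e_{wab}^*(Uy_{wab}),
\qquad y_{wab}=(-1)^bz_{wa}-z_w .
\]
Here $y_{wab}=\sum_v\gamma_ve_{wv}$, where $1\le|v|\le3$, $v\ne ab$,
$\sum|\gamma_v|\le12$, and the $\gamma_v$ depend only on $a,b$.

Fix $n\ge1$, $a$, and $b$, and let $c$ be the class of the words $wab$ with
$|w|=n$. Split the words $w$ into maximal groups $A$ within which only the
letters in positions $i\le n-1$, $i\equiv c$, vary. Then
$|A|\ge2^{\lfloor(n-1)/12\rfloor}$. The words $wab$, $w\in A$, lie in different
blocks. For each $v$ as above, the words $wv$, $w\in A$, have a common class
different from $c$, so they lie in one block. Hence, for all signs,
\[
\Bigl\|\sum_{w\in A}\pm e^*_{wab}\Bigr\|\le1,\qquad
\Bigl\|\sum_{w\in A}\pm y_{wab}\Bigr\|\le12|A|^{1/2}.
\]
Let $F_n$ be the finite set of all vectors $|A|^{-1}\sum_{w\in A}\pm y_{wab}$.
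Their norms are $O(2^{-n/24})$, and averaging over the signs gives
$|\tau_{n+1}(U)-\tau_n(U)|\le\max_{y\in F_n}\|Uy\|$. The set
$K=\{0,z_0,z_1\}\cup\bigcup_nn^2F_n$ is compact, and for $U$ of finite rank we
obtain
\[
1=\lim_n\tau_n(\id-U)\le C\max_{y\in K}\|y-Uy\| .\qedhere
\]
\end{proof}

\section{Realization theorems}\label{S3}

We fix a list $\Psi$ and integers $0=m_0<m_1<\dots$ such that $\psi_t$ is
supported on $[1,m_t]$.

\subsection{In space}
Here we prove Theorem \ref{real} in case (a). First we realize $Y_\Psi$ in a
network, and then the network in a domain.

\subsubsection{The network}

\begin{proposition}\label{net}
There is a network with the following properties. Its vertex set is the union of
disjoint finite layers $V_0,V_1,\dots$, where $V_0$ is a single point. Each edge
joins two consecutive layers and has $c_e>0$, and each vertex of $V_{t+1}$ has a
neighbor in $V_t$. Finally, there are linear maps $J_0$ and $R_0$ such that
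$R_0J_0=\id$ on $Y_\Psi$ and
\[
\sup|J_0y|+\E(J_0y)^{1/p}\le C\|y\|_\Psi,\qquad
\|R_0a\|_\Psi\le C\E(a)^{1/p}.
\]
\end{proposition}

\begin{proof}
Let $r_s$ be positive rational numbers, to be chosen shortly. Let
$\Xi=\prod_s[0,r_s)$, with the product $\mathbf P$ of the normalized Lebesgue
measures. For each $s$ take $\chi_s\in C_c^\infty(0,r_s)$ with mean value $1$
and $0\le\chi_s\le1+2^{-s}$. Put $\chi^m(\xi)=\prod_{s\le m}\chi_s(\xi_s)$, so
that $\chi^m\le3$. The \emph{mean slopes} of $f\in L^1(\mathbf P)$ are
\[
\beta_s(f)=-\lim_{m\to\infty}\int f\,\partial_s\chi^m\,d\mathbf P .
\]
The limit exists, because the functions $\partial_s\chi^m$ are bounded uniformly
in $m$ and the sequence stabilizes if $f$ depends on finitely many variables. We
have $\beta_s(1)=0$ and $\beta_s(\xi_{s'})=\delta_{ss'}$. Writing
$\beta=(\beta_s)$, we also have $|\psi_t(\beta(f))|\le K_t\|f\|_1$, where
$K_t=3\sum_s|\psi_{t,s}|\,\|\chi_s'\|_\infty$.

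The parameters are chosen by induction. Put $M_1=1$, and take
$r_1,\dots,r_{m_1}$ with sum at most $1$. Suppose $r_s$ and $\chi_s$ are known
for $s\le m_t$, where $t\ge1$. Put $M_{t+1}=\max(2M_t,2^tK_t)$. Take a small
number $h_t$ of which $r_1,\dots,r_{m_t}$ and the previous $h$'s are integral
multiples. Let $\tau_t=q_th_t$, where $q_t$ is a common denominator of the
entries of $\psi_t$. If $h_t$ is small, then the support of $\chi^{m_t}$ remains
inside $\Xi$ after the shift by $\tau_t\psi_t$, and
\begin{equation}\label{quot}
\Bigl\|\frac{\chi^{m_t}(\cdot-\tau_t\psi_t)-\chi^{m_t}}{\tau_t}
+\sum_s\psi_{t,s}\,\partial_s\chi^{m_t}\Bigr\|_\infty\le2^{-t}.
\end{equation}
We take $h_t$ and the next group of the $r_s$ so small that also
\begin{equation}\label{mesh}
m_th_t+\sum_{m_t<s\le m_{t+1}}r_s\le2^{-t}/M_{t+1}.
\end{equation}
With $h_0=0$, this is true for $t=0$ as well. In particular, $\sum r_s\le2$.

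Let $\mathcal G_t$ be the partition of $\Xi$ by the grid of mesh $h_t$ in the
first $m_t$ coordinates; $\mathcal G_0=\{\Xi\}$. The elements of all these
partitions are our vertices. Join each $Q\in\mathcal G_{t+1}$ to the element of
$\mathcal G_t$ containing it, with $c_e=M_{t+1}^p\mathbf P(Q)$. If $\psi_t\ne0$,
we also join $Q\in\mathcal G_t$ to $Q+\tau_t\psi_t$ whenever the latter set lies
in $\Xi$, with $c_e=\tau_t^{-p}\mathbf P(Q)$. Let $\E_t$ be the part of the
energy that comes from these last edges.

Put $J_0y(Q)=\sum_sy_s\xi_{Q,s}$, where $\xi_Q$ is the lower corner of $Q$. Then
$|J_0y|\le2\|y\|_\infty$ and $\E_t(J_0y)\le|\psi_t(y)|^p$. By \eqref{mesh}, the
edges between $\mathcal G_t$ and $\mathcal G_{t+1}$ contribute at most
$(2^{-t}\|y\|_\infty)^p$. This proves the first estimate.

Conversely, let $\E(a)\le1$. The values of $a$ on $\mathcal G_t$ define a step
function $f_t$ on $\Xi$, and $\|f_{t+1}-f_t\|_p\le1/M_{t+1}$. So, $f_t$
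converges to some $f$, with $\|f-f_t\|_1\le2/M_{t+1}$ and $\|f_t-f_0\|_1\le2$.
Put $R_0a=\beta(f)$. If $a=J_0y$, then $f=\sum y_s\xi_s$, whence $R_0J_0y=y$. In
general, $|\psi_t(\beta(f-f_t))|\le2^{1-t}$. Next,
\[
\int\frac{f_t(\cdot+\tau_t\psi_t)-f_t}{\tau_t}\,\chi^{m_t}\,d\mathbf P
=\int(f_t-f_0)\,\frac{\chi^{m_t}(\cdot-\tau_t\psi_t)-\chi^{m_t}}{\tau_t}\,d\mathbf P .
\]
The modulus of the left-hand side is at most $3\E_t(a)^{1/p}$. By \eqref{quot},
the right-hand side differs from $\psi_t(\beta(f_t))$ by at most $2^{1-t}$.
Thus, $|\psi_t(R_0a)|\le3\E_t(a)^{1/p}+2^{2-t}$, and the second estimate
follows.

It remains to remove the edges inside the layers. We replace each edge $e$
inside $\mathcal G_t$ by two edges of weight $2^{p-1}c_e$ through a new vertex,
which is placed in the $(t+1)$th layer. Extension by the mean of the two end
values preserves the energy, and restriction does not increase it.
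\end{proof}

\subsubsection{The domain}
Let $n=3$. The weights $c_e$ are very large in deep layers, and a single passage
in a bounded domain cannot imitate them. We therefore represent each vertex by
many thin bricks and each edge by many bridges.

Let $N_t=|V_t|$, let $E_t$ be the set of edges between $V_t$ and $V_{t+1}$, and
put $\nu_t=3^{-t}/(12N_tN_{t+1})$. Choose a nonincreasing sequence of positive
rational numbers $b_t$, with $b_{-2}=b_{-1}=b_0=1$, such that the ratios
$b_{t-2}/(3b_{t+1})$, $t\ge0$, are integers and
\begin{equation}\label{S}
S=\sum_{t\ge0}\frac{b_{t-2}}{\nu_t}\sum_{e\in E_t}c_e<\infty .
\end{equation}

A \emph{cell} of level $t$ is a box that has the form
$(0,b_{t-2})\times(0,3b_t)\times(0,3b_{t-1})$ in its own coordinates
$(\xi,\eta,\zeta)$. It contains $N_t$ \emph{bricks}
\[
(0,b_{t-2})\times\Bigl(\frac{2i-2}{2N_t}\,b_t,\frac{2i-1}{2N_t}\,b_t\Bigr)
\times(0,b_{t-1}),\qquad i=1,\dots,N_t,
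\]
labeled by the vertices of $V_t$. Its upper third is divided into the boxes
\[
(3jb_{t+1},3(j+1)b_{t+1})\times(0,3b_t)\times(2b_{t-1},3b_{t-1}).
\]
These are the cells of level $t+1$; their own coordinates are
$(\zeta-2b_{t-1},\ \xi-3jb_{t+1},\ \eta)$. We start with one cell of level $0$.
The axes of every cell are a permutation of the original ones. By induction, the
bricks with a given label in $V_t$ have total volume $3^{-t}/(2N_t)$.

Seen along the $\zeta$-axis of a cell, each of its bricks crosses each brick of
the next level in that cell. Fix $e=vv'\in E_t$ with $v\in V_t$. Put
$\sigma=b_{t-1}$, and let $k=k_i$, where $i$ is the direction of the
$\zeta$-axis at level $t$. In each cell of level $t$, let $F_e$ be the set of
points $(\xi,\eta)$ over which there are both a brick labeled $v$ and a brick
labeled $v'$. It is a union of congruent rectangles. The set
$F_e\times(0,\sigma)$ occupies the fraction $1/(6N_{t+1})$ of each brick labeled
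$v$. The set $F_e\times(2\sigma,3\sigma)$ occupies the fraction $1/(2N_t)$ of
each brick labeled $v'$. Taken over all cells, either set has volume $\nu_t$.

Put
\begin{equation}\label{theta}
\theta_e=\frac{c_e\sigma^{kp}}{2S\nu_t};
\end{equation}
by \eqref{S}, $\theta_e\le1/2$. Cut $F_e$ into congruent rectangles of diameter
at most $\theta_eb_{t-2}$. In each of them take a concentric open rectangle of
relative area $\theta_e$, to be called a \emph{window}. Let $B_e$ be the union
of the \emph{bridges} (window)$\times(0,3\sigma)$ over all cells of level $t$.

Let $\Omega$ be the union of all bricks and all bridges. This set is open and
bounded. It is connected, because each brick of positive level is joined to a
brick of the preceding level. The middle third of a bridge meets no brick and no
other bridge. Every point lies in at most two of the sets $B_e$.

\subsubsection{The estimates}
Take a smooth function $\omega$ equal to $0$ on $(-\infty,1]$ and to $1$ on
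$[2,\infty)$. For a bounded function $a$ on the network, let $J_1a$ be equal to
$a(v)$ on the bricks labeled $v$, and to $a(v)+(a(v')-a(v))\omega(\zeta/\sigma)$
on $B_e$. This function is smooth in $\Omega$. On $B_e$ its only nonzero
derivatives are the pure ones in $\zeta$, and by \eqref{theta},
\[
\int_{B_e}|\partial_\zeta^jJ_1a|^p\le C\theta_e\nu_t\sigma^{-jp}|a(v)-a(v')|^p
\le Cc_e|a(v)-a(v')|^p,\qquad1\le j\le k.
\]
By the definition of the $k_i$, it follows that
$\|J_1a\|_T\le C(\sup|a|+\E(a)^{1/p})$.

For $u\in W^T_p(\Omega)$, let $R_1u(v)$ be the average of $u$ over all bricks
labeled $v$. Clearly, $R_1J_1a=a$. We claim that, for $e=vv'\in E_t$,
\begin{equation}\label{edge}
|R_1u(v)-R_1u(v')|\le Cc_e^{-1/p}\|\partial_\zeta^ku\|_{L^p(B_e)}
+Cb_{t-2}\nu_t^{-1/p}\|\nabla u\|_{L^p(\Omega)} .
\end{equation}

Take $g_0\in C_c^\infty(0,1)$ and $g_1\in C_c^\infty(2,3)$ with integral $1$ and
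with the same moments of orders less than $k$. Then $g_1-g_0$ is the $k$th
derivative of a function in $C_c^\infty(0,3)$. For $i=0,1$, let $L_i$ be the
average of
\[
\sigma^{-1}\int u(\xi,\eta,\zeta)\,g_i(\zeta/\sigma)\,d\zeta
\]
over all windows of $e$, and let $\bar L_i$ be its average over all the sets
$F_e$. Integration by parts, the H\"older inequality, and \eqref{theta} give
\[
|L_1-L_0|\le C\sigma^k(\theta_e\nu_t)^{-1/p}\|\partial_\zeta^ku\|_{L^p(B_e)}
\le Cc_e^{-1/p}\|\partial_\zeta^ku\|_{L^p(B_e)} .
\]

For the remaining comparisons we use the Poincar\'e inequality on a box $\Pi$ in
the following form. If $g$ is supported on $E\subset\Pi$, $\int g=1$, and
$|g|\le C/|E|$, then $\int ug$ differs from the average of $u$ over $\Pi$ by at
most $C\diam\Pi\,|E|^{-1/p}\|\nabla u\|_{L^p(\Pi)}$. We apply this to each small
rectangle and its window, for each fixed $\zeta$. After averaging and the
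H\"older inequality, we get
\[
|L_i-\bar L_i|\le C\theta_eb_{t-2}(\theta_e\nu_t)^{-1/p}\|\nabla u\|_p
\le Cb_{t-2}\nu_t^{-1/p}\|\nabla u\|_p .
\]
Next we apply it to each brick labeled $v$ or $v'$. These bricks have diameter
at most $2b_{t-2}$, and the sets $F_e\times\R$ occupy the same fraction of all
bricks with the same label. Therefore,
\[
|\bar L_0-R_1u(v)|+|\bar L_1-R_1u(v')|\le Cb_{t-2}\nu_t^{-1/p}\|\nabla u\|_p .
\]
This proves \eqref{edge}.

We raise \eqref{edge} to the power $p$, multiply by $c_e$, and sum. Since $T$ is
full, \eqref{S} and the bounded overlap of the $B_e$ show that
$\E(R_1u)\le C\|u\|_T^p$. Thus, $J=J_1J_0$ and $R=R_0R_1$ are as required. If
$n>3$, we take the domain $\Omega\times(0,1)^{n-3}$, let $Jy$ be independent of
the new variables, and average over them before applying $R$. Case (a) is
proved.

\begin{remark}\label{bv}
Let $p=1$ and $T=\{\id,\partial_1,\partial_2,\partial_3\}$. Every
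$u\in BV(\Omega)$ is the $L^1$-limit of smooth functions whose gradients have
$L^1$-norms tending to $|Du|(\Omega)$. By the Fatou lemma,
$\E(R_1u)\le C|Du|(\Omega)$. So, $Y_\Psi$ is also complemented in $BV(\Omega)$,
and this space may fail the approximation property.
\end{remark}

\subsection{On the plane}
Now let $n=2$ and $k\ge2$, and denote the coordinates by $(\xi,\eta)$. We shall
build a domain of almost rigid plates joined by hinges. A function with small
$k$th derivatives is then close to a piecewise polynomial one, and the sizes of
its creases obey linear equations that we can prescribe.

\subsubsection{Circuits}
A \emph{circuit} is a finite family of nonvertical segments (\emph{wires}) in
the unit square, oriented from left to right and meeting only at their endpoints
(\emph{nodes}). Each interior node must be either a simple crossing of two
straight lines or a \emph{gate}, which has at least one incoming wire and
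exactly $k$ outgoing ones. Each node on the boundary belongs to one wire, called
an \emph{input} or an \emph{output} according to its orientation. No wire touches
the bottom side. The wires cut the square into \emph{faces}. Every face lies
between two piecewise linear graphs, so it is a simple polygon.

Let $l_e=\eta-\lambda_e\xi-\mu_e$ be the affine function vanishing on the wire
$e$. A \emph{signal} is a family of numbers $\alpha_e$ such that
\begin{equation}\label{node}
\sum_{e\text{ incoming}}\alpha_el_e^{k-1}=\sum_{e\text{ outgoing}}\alpha_el_e^{k-1}
\end{equation}
at each interior node. For $k$ distinct lines through a node, the powers
$l^{k-1}$ form a basis of the polynomials homogeneous of degree $k-1$ about this
node. So, arbitrary values on the inputs determine a unique signal. If
\eqref{node} holds only up to errors of size $\varkappa$, then $(\alpha_e)$
differs by $O(\varkappa)$ from the signal with the same inputs.

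A signal determines a \emph{spline}: at a given point, it is the sum of
$\alpha_el_e^{k-1}$ over the wires passing below this point. By \eqref{node},
the spline is a single polynomial on each face. Its upward jump across $e$ is
$\alpha_el_e^{k-1}$.

\begin{lemma}\label{circ}
Let $0\le m\le m'$, let $g\ne0$, and let $\psi$ be a linear form in
$y_1,\dots,y_{m'}$. There is a circuit with $m'$ inputs and with the following
properties.

\textup{(i)} The first $m$ inputs are horizontal and start on the left side at
the heights $1/(s+1)$, $s=1,\dots,m$. The other inputs start on the top side.

\textup{(ii)} There are $m'$ horizontal outputs ending on the right side at the
heights $1/(2s+2)$, $s=1,\dots,m'$. The other outputs end on the top side.

\textup{(iii)} If the inputs carry the values $y_s$, then the horizontal outputs
carry $gy_s$. If $\psi\ne0$, then some horizontal wire, said to be marked,
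carries $\psi(y)$.
\end{lemma}

\begin{proof}
Suppose that a wire of slope $\lambda$ enters a gate with outgoing slopes
$\lambda_1,\dots,\lambda_k$. By the Lagrange interpolation formula, it
contributes to the $i$th outgoing wire its own value times
$\prod_{r\ne i}(\lambda-\lambda_r)/(\lambda_i-\lambda_r)$. This gives us three
operations.

\emph{Splitting and turning.} If no $\lambda_r$ equals $\lambda$, all these
factors are nonzero.

\emph{Removal.} An unwanted wire can be ended, as early as we wish, in a gate
whose outgoing wires are so steep that they reach the top side.

\emph{Addition.} Let $\lambda_1=0\ne\lambda$. The factor for the horizontal
outgoing wire is $\prod_{r\ge2}(1-\lambda/\lambda_r)$, and it can be given any
value other than $0$ and $1$. A horizontal wire entering the same gate
contributes its value to this outgoing wire unchanged.

In the left third of the square, we split each input into as many wires as we
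need. In the middle third, we lead them obliquely to gates on $m'+1$ horizontal
lines, which are the lines of the outputs and one more for $\psi$. There we add
them with the required coefficients, using two wires if the required factor
happens to be $1$. All other wires are removed, and so is the wire carrying
$\psi(y)$ after a piece of it has been marked. We choose each new oblique
segment in general position, except for those whose slopes were used to tune a
factor. These last are removed before they meet anything. Then all unintended
intersections are simple crossings.
\end{proof}

\subsubsection{The domain}
Let $S_1,S_2,\dots$ be adjacent squares of sides $2^{-j}$, standing on the
$\xi$-axis in this order. Put $g=2^{2/p-1/2}$ and choose indices
$j_1<j_2<\cdots$. In $S_{j_t}$ we place a scaled copy of the circuit of Lemma
\ref{circ} for $(m,m',\psi)=(m_{t-1},m_t,\psi_t)$. In each square between
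$S_{j_t}$ and $S_{j_{t+1}}$ we place a copy of one fixed circuit for
$(m_t,m_t,0)$. The squares before $S_{j_1}$ are empty. The horizontal outputs in
$S_j$ continue as the horizontal inputs in $S_{j+1}$.

Below, $C$ depends only on $k$ and $p$, while $C_j$ may also depend on the
unscaled circuits in $S_{j-1}$, $S_j$, and $S_{j+1}$. All circuits are fixed
before the indices $j_t$ are chosen. Taking the $j_t$ sparse and large, we
ensure that $C_j=O(j)$.

When working in $S_j$, we map it onto the unit square and multiply functions by
$2^{j(k-2/p)}$. This \emph{normalization} preserves $\|\nabla^ku\|_p$, and it
multiplies the values of a signal by $2^{j(1-2/p)}$. Define $A=A_j$,
$\varepsilon$, $N$, and $\delta$ by
\begin{equation}\label{par}
A=2^{j/2},\qquad\varepsilon=A^{-1/4},\qquad N=\lceil A^{1/8}\rceil,\qquad
\delta\varepsilon^{1-p}=A^{-p}N^{-1}.
\end{equation}
Note that $\delta\le\varepsilon$ and $N\varepsilon\le2A^{-1/8}$. By the choice
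of $g$, a horizontal output with the normalized value $gA_jy_s$ in $S_j$ has the
normalized value $A_{j+1}y_s$ in $S_{j+1}$.

In each face, we move every side that is a wire inwards by $\varepsilon$. The
resulting open polygon is called a \emph{chamber}. It is a bi-Lipschitz image of
the face, with constants independent of $\varepsilon$. Chambers in adjacent
squares are glued along their common open segments.

A \emph{neck} is an open rectangle of width $\delta$ and length $4\varepsilon$
that is centered on a wire and perpendicular to it. Its ends lie in two squares
of side $\varepsilon$, one in each adjacent chamber. The neck together with
these squares will be called a \emph{dumbbell}. We put necks at the two
endpoints of the middle third of every wire. On a marked wire we put $N$ equally
spaced necks, including these two. If the $j_t$ are large, all this is possible
and the dumbbells are disjoint. The glued chambers and the necks form a bounded
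domain $\Omega$.

\subsubsection{The operator $J$}
Let $y\in Y_\Psi$. In each $S_j$ we take the signal with the normalized inputs
$A_jy_s$. The resulting splines agree across the common sides of the squares.
Let $Jy$ be equal to the spline on the chambers. On a neck of the wire $e$, let
$Jy=P+\omega\alpha_el_e^{k-1}$. Here $P$ is the polynomial below $e$, and
$\omega$ is a standard cut-off that passes from $0$ to $1$ across the gap and
depends only on the signed distance to $e$ divided by $\varepsilon$.

The $k$th derivatives of $Jy$ vanish outside the necks. A neck contributes at
most $C_j|\alpha_e|^p\delta\varepsilon^{1-p}$ to $\int|\nabla^kJy|^p$, and $C_j$
can be replaced by $C$ on a horizontal wire. By \eqref{par}, the marked wire in
$S_{j_t}$ contributes at most $C|\psi_t(y)|^p$. The other wires in $S_j$
contribute at most $C_jN^{-1}\|y\|_\infty^p$, which is summable in $j$. The
normalized derivatives of order less than $k$ are bounded by
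$C_jA\|y\|_\infty$. In the original scale, their $L^p$-norms on $\Omega\cap S_j$
are at most $2^{-j}C_jA_j\|y\|_\infty$, which is also summable. Hence
$\|Jy\|_{W^{k,p}(\Omega)}\le C'\|y\|_\Psi$, with $C'$ independent of $y$.

\subsubsection{The operator $R$}
Let $u\in W^{k,p}(\Omega)$ and $\|\nabla^ku\|_p\le1$. For a chamber or a
rectangle $G\subset\Omega$, let $P_G$ be the polynomial of degree less than $k$
whose derivatives of all orders less than $k$ have the same averages over $G$ as
those of $u$. Iterating the Poincar\'e inequality, we get
\[
\|\nabla^i(u-P_G)\|_{L^p(G)}\le C(\diam G)^{k-i}\|\nabla^ku\|_{L^p(G)},
\]
with $C_j$ in place of $C$ for a chamber. If $G$ and $G'$ lie in a disk $B$ of
radius $r$, it follows that
\begin{equation}\label{comp}
\sup_B|\nabla^i(P_G-P_{G'})|\le Cr^{k-i}|G\cap G'|^{-1/p}
\|\nabla^ku\|_{L^p(G\cup G')},\qquad i<k,
\end{equation}
with the same convention. Indeed, such a bound holds at some point of
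$G\cap G'$, and the oscillation over $B$ is estimated by downward induction on
$i$.

For a wire $e$, let $D_e$ be the polynomial of the chamber above $e$ minus that
of the chamber below. Put $\alpha_e=\partial_\eta^{k-1}D_e/(k-1)!$. Consider a
dumbbell $H$ on $e$ with center $z$. We use \eqref{comp} to compare each of the
two chambers with the corresponding square of $H$; the error is at most
$C_j\varepsilon^{-2/p}\le C_jA^{1/2}$. Then we compare each square with the
neck. Since $\varepsilon(\varepsilon\delta)^{-1/p}=AN^{1/p}$, we arrive at
\begin{equation}\label{jet}
|\nabla^iD_e(z)|\le C\varepsilon^{k-1-i}AN^{1/p}\|\nabla^ku\|_{L^p(H)}
+C_jA^{1/2},\qquad i<k .
\end{equation}

For $i\le k-2$, the right-hand side is at most $C_jA^{7/8}$. If a polynomial of
degree less than $k$ vanishes together with its derivatives of orders up to
$k-2$ at two points of $e$, then it is homogeneous of degree $k-1$ about both
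points, so it is a multiple of $l_e^{k-1}$. Applying \eqref{jet} at the two
extreme necks, we therefore get
\[
D_e=\alpha_el_e^{k-1}+O(C_jA^{7/8}).
\]
At an interior node, the sums of the $D_e$ over the incoming and over the
outgoing wires telescope to the same polynomial. So, the numbers $\alpha_e$
satisfy \eqref{node} up to errors $O(C_jA^{7/8})$. Furthermore, the polynomials
of two glued chambers differ by $O(C_j)$. To see this, compare both with a fixed
square that straddles their common segment.

Let $y^{(j)}_s$ be the value of $\alpha/A_j$ on the $s$th input in $S_j$. By
what has been proved and Lemma \ref{circ},
$|y_s^{(j+1)}-y_s^{(j)}|\le C_jA_j^{-1/8}$. Thus, the limits
$(Ru)_s=\lim_jy_s^{(j)}$ exist, and
\[
|(Ru)_s-y_s^{(j)}|=O(j2^{-j/16})
\]
uniformly in $s$ and $u$. The operator $R$ is linear, and $RJy=y$ because $Jy$
is a polynomial of degree less than $k$ on each chamber.

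Finally, let $j=j_t$ with $\psi_t\ne0$, and let $e$ be the marked wire. Then
$|\alpha_e/A-\psi_t(y^{(j)})|\le C_jA^{-1/8}$. Among the $N$ dumbbells on $e$
there is one with
$\|\nabla^ku\|_{L^p(H)}\le N^{-1/p}\|\nabla^ku\|_{L^p(\Omega\cap S_j)}$. For
this dumbbell, \eqref{jet} with $i=k-1$ gives
\[
|\alpha_e|/A\le C\|\nabla^ku\|_{L^p(\Omega\cap S_j)}+C_jA^{-1/2}.
\]
Since $\sum_s|\psi_{t,s}|\le C_{j_t}$, we conclude that
\[
|\psi_t(Ru)|\le C\|\nabla^ku\|_{L^p(\Omega\cap S_{j_t})}+O(j_t^22^{-j_t/16}).
\]
Summation of the $p$th powers shows that $R$ is bounded from $W^{k,p}(\Omega)$
to $Y_\Psi$. This proves case (b) of Theorem \ref{real}, and so completes the
proofs of Theorems \ref{main1} and \ref{main3}.

\end{document}
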